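\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\db}{\overline\partial}
\newcommand{\git}{/\hspace{-3pt}/}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\def\ka{K\"ahler}

\begin{document}

\title[Moduli of cscK manifolds: transcendental classes]
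{Moduli of K\"ahler Manifolds of Constant Scalar Curvature:\\ Transcendental Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moduli spaces of compact \ka\ manifolds of constant scalar curvature were constructed by Fujiki and Schumacher when the automorphism groups do not jump, and by Dervan and Naumann when the \ka\ class is integral. Here both hypotheses are removed. The moduli space is a Hausdorff complex space, locally an analytic GIT-quotient. The main step is to show, for an arbitrary \ka\ class, that a manifold has at most one smooth degeneration of constant scalar curvature. For integral classes this is a theorem of Chen and Sun.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact, connected complex manifold and $\kappa\in H^2(X,\R)$ a \ka\ class. The pair will be called a {\em polarized manifold}, with no rationality assumed, and a {\em cscK manifold} if $\kappa$ contains a \ka\ metric of constant scalar curvature. A coarse moduli space of non-uniruled polarized manifolds was constructed by Fujiki \cite{fu} and Schumacher \cite{sch}. In \cite{f-s} they treated cscK manifolds, uniruled or not, in families where the dimension of the automorphism group is constant. Dervan and Naumann \cite{d-n} allowed arbitrary automorphism groups in the case where $\kappa$ is the class of an ample line bundle. Their space is glued from GIT-quotients of Kuranishi spaces (see also Inoue \cite{in} for Fano manifolds).

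This article deals with the remaining problem, the existence of a moduli space with no hypothesis on either the class or the automorphisms. Simple examples lie outside both earlier constructions. The projectivization of a unitary flat bundle over a non-algebraic torus carries a cscK metric, which is locally a product. It has no rational \ka\ class, and its automorphism group jumps when the bundle becomes trivial.

Where the automorphism group jumps, a cscK manifold in general has small deformations without such a metric. These must be identified with a cscK manifold to which they degenerate. For this identification to be independent of the chart, one has to know that the degeneration is unique. Chen and Sun \cite{c-s} proved this for integral classes.

Uniqueness will be proved here for all \ka\ classes (Theorem~\ref{th:unique}). It leads to a Hausdorff reduced complex space of all cscK manifolds, which is characterized by a universal property and whose weak normalization is a coarse moduli space (Theorem~\ref{th:main}). The Weil-Petersson metric, which is also studied in \cite{f-s,d-n}, will not be considered.

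The reduction of the cscK equation to a finite-dimensional moment map goes back to Sz\'ekelyhidi \cite{sz} and Br\"onnle \cite{br}. For later versions, and for the use of the flow of this moment map, see Dervan-Hallam \cite{d-h} and Ortu \cite{or}. A proof is included, because the parameter spaces are singular and estimates are needed. The idea of comparing degenerations through the Calabi flow is that of \cite{c-s}. In the present argument the Calabi flow itself is never solved. The finite-dimensional flow satisfies its equation up to an error that is integrable in time, and this keeps any two such paths at a bounded distance. An estimate of Darvas \cite{da}, valid in every \ka\ class, then leads to a uniform bound for the metrics. For the relation to K-polystability in transcendental classes see \cite{sd}.

\section{Analytic GIT-Quotients}\label{se:git}
Unless stated otherwise complex spaces are reduced. They may have uncountably many components.

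Let a compact Lie group $K$ with Lie algebra $\fk$ act unitarily on a vector space $V$. Let $G$ be the complexification of $K$, and $\pi:V\to V\git G$ the quotient. A point $b\in V$ is called {\em polystable} if its orbit is closed, {\em null} if $\pi(b)=\pi(0)$, and {\em minimal} if it has the least norm in its fiber of $\pi$. Let $B\subset V$ be a ball about $0$, and $S\subset B$ a closed $K$-invariant analytic subset containing $0$. The following facts are classical.
\begin{itemize}
\item[(a)] Each fiber of $\pi$ contains exactly one closed orbit. It contains the minimal points, and it lies in the closure of all other orbits of the fiber, which have larger dimension. A point at which a $K$-invariant hermitian norm is critical along the orbit is polystable. The images of the balls about $0$ form a fundamental system of open neighborhoods of $\pi(0)$ \cite{k-n,schw}.
\item[(b)] If $s_0$ is polystable and $\pi(s)=\pi(s_0)$, then $s_0=\lim_{z\to0}\lambda(z)gs$ for some $g\in G$ and some one-parameter subgroup $\lambda:\C^*\to G$ \cite{bi}.
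\item[(c)] The set $S\git G:=\pi(S)$ is closed and analytic in $\pi(B)$. Every $K$-invariant holomorphic germ on $(S,0)$ is the pull-back of a holomorphic germ on $S\git G$ \cite{sn,he}.
\item[(d)] Let $s_0$ be minimal and $N$ the orthogonal complement of $T_{s_0}(Gs_0)$. Then $G_{s_0}$ is the complexification of $K_{s_0}$, and $n\mapsto s_0+n$ induces a map $N\git G_{s_0}\to V\git G$ that is locally biholomorphic at the origin. For small polystable $n$ the point $s_0+n$ is polystable. The conjugacy classes of stabilizers of polystable points define a finite algebraic stratification of $V\git G$. The stratum through $\pi(s_0)$ is locally the biholomorphic image of $s_0+N^{G_{s_0}}$ \cite{lu}.
\end{itemize}

\begin{lemma}\label{le:convex}
Let $s\in S$ and $g=k\exp(i\xi)$ with $k\in K$, $\xi\in\fk$. If $gs\in B$, then $\exp(it\xi)s\in S$ for $0\le t\le1$, and $gs\in S$. The minimal points over $\pi(s)$ belong to $S$.
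\end{lemma}
\begin{proof}
The function $|\exp(it\xi)s|^2$ is convex, so that the path stays in $B$. The holomorphic vector field $\xi$ preserves the ideal of $S$, and hence so does $i\xi$. Thus the path stays in $S$. A minimal point over $\pi(s)$ lies in $B$ and in the closure of $Gs$, hence in $S$.
\end{proof}

\begin{lemma}\label{le:descent}
\begin{itemize}
\item[(i)] Let $s_0\in S$ be minimal. Let $\psi$ be a holomorphic map, defined on a neighborhood $W$ of $s_0$ in $S$, which is constant on the fibers of $\pi$. Then $\pi(W)$ is a neighborhood of $\pi(s_0)$ in $S\git G$, and the induced map is holomorphic near $\pi(s_0)$.
\item[(ii)] Outside a nowhere dense analytic subset of $S\git G$, the map $S\to S\git G$ has local holomorphic sections consisting of polystable points.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of those $n$ in a small ball of $N$ for which $s_0+n\in S$. By (a) and (d) every $q\in S\git G$ near $\pi(s_0)$ equals $\pi(s_0+n)$ for some small polystable $n$. The point $s_0+n$ lies on the closed orbit over $q$, which meets $S$. Hence $n\in\Sigma$ by Lemma~\ref{le:convex}. So the germ of $S\git G$ at $\pi(s_0)$ is the germ of $\Sigma\git G_{s_0}$ at the origin. The map $n\mapsto\psi(s_0+n)$ is $K_{s_0}$-invariant, and (i) follows from (c).

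Each irreducible component of $S\git G$ lies in a single stratum, after a proper analytic subset has been removed. Remove the intersections with the other components as well. At the remaining points the inverse of $\pi$ on $s_0+N^{G_{s_0}}$ gives the required section. Its values lie in $S$ by the argument above.
\end{proof}

\section{Moduli Spaces of Polarized Manifolds}
A {\em family} of polarized manifolds is a proper smooth holomorphic map $f:\cY\to T$ with connected fibers $Y_t$, together with a section of $R^2f_*\R$ whose values are \ka\ classes. Isomorphisms are required to preserve these classes.

\begin{definition}
A polarized manifold $Y$ {\em degenerates} to $X$, if there are a family $\cY\to T$ and a convergent sequence $t_j\to t_0$ with $Y_{t_j}\simeq Y$ for $j\geq1$ and $Y_{t_0}\simeq X$. It is called {\em semistable}, if it degenerates to a cscK manifold.
\end{definition}
By Kuranishi's theorem this includes $C^\infty$ limits of complex structures with a fixed \ka\ class, which is the setting of \cite{c-s}.

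\begin{definition}\label{de:moduli}
A Hausdorff complex space $\cM$ is a {\em moduli space of cscK manifolds}, if it has the following properties:
\begin{itemize}
\item[(i)] Its points are the isomorphism classes of cscK manifolds.
\item[(ii)] For every family of semistable manifolds over a space $T$, the map $T\to\cM$ that takes $t$ to the class of a cscK degeneration of $Y_t$ is well defined and holomorphic.
\item[(iii)] A map $\chi:\cM\to\cQ$ to a complex space is holomorphic, if its compositions with all the maps in {\rm(ii)} are holomorphic.
\end{itemize}
\end{definition}
These properties determine $\cM$. They imply that $\cM$ corepresents the functor of families of semistable manifolds. Indeed, by continuity a natural transformation from this functor to a Hausdorff complex space takes the same value on a manifold and on its cscK degeneration.

For a coarse moduli space only families with cscK fibers may be used in (iii). Following Buchdahl and Schumacher \cite{b-s}, the weak normalization $\widehat\cM$ will be called a {\em coarse moduli space with distinguished topology}, if in addition:
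{\it
\begin{itemize}
\item[(iv)] A continuous map $\chi:\widehat\cM\to\cQ$ is holomorphic, if it induces a holomorphic map on the base of every family of cscK manifolds over a weakly normal space.
\end{itemize}}

\section{Summary of Known Results}\label{se:known}
Let $(X,\kappa)$ be a cscK manifold of dimension $m$. Denote by $M$ the underlying smooth manifold, by $I$ the complex structure, and by $\omega=g(I\cdot,\cdot)$ a cscK metric in $\kappa$. From now on $K$ is the compact group of holomorphic isometries. With $d^cu=-du\circ I$ one has $\iota_{\nabla u}\omega=d^cu$. The hamiltonian field of $u$ is $\xi_u=I\nabla u$. Let $\fh$ be the space of functions $h$ of mean zero with $\xi_h\in\fk$, equipped with the $L^2$ product.

\subsection{Automorphisms}\label{su:aut}
By the theorem of Matsushima and Lichnerowicz, the map $\fk\otimes\C\to H^0(X,T_X)$ is onto, and $\fk$ is the sum of $\{\xi_h:h\in\fh\}$ and the space of parallel fields. The linearization of $u\mapsto\Scal(\omega+dd^cu)$ at $0$ is $-L$, where $L$ is a non-negative, self-adjoint elliptic operator with kernel $\R\oplus\fh$ (see \cite{l-s}). Two cscK metrics in the same class differ by an element of $\Aut_0(X)$ \cite{b-b}.

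The action of $H^0(X,T_X)$ on $H^1(X,T_X)$ is complex linear. If $\xi$ is parallel, then $\xi$ and $I\xi$ both lie in $\fk$ and act by skew-hermitian maps. Hence parallel fields act trivially on $H^1(X,T_X)$.

\subsection{The Kuranishi family}\label{su:kur}
Kuranishi's construction \cite{ku}, carried out with the metric $g$, assigns to a small harmonic form $v\in H^1(X,T_X)$ a Beltrami differential $v+O(|v|^2)$. It is smooth on $M$, holomorphic in $v$, and $K$-equivariant. Over the analytic set where it is integrable one obtains a holomorphic family, which is complete at all points near $0$. The group $K$ acts on this family by biholomorphic maps (see \cite{doa}). The Hodge numbers of the fibers $X_s$ are constant near $0$.

Let $S$ be the set of parameters for which the image of $\kappa$ in $H^2(X_s,\cO)$ vanishes. It is analytic and $K$-invariant. For $v$ in its Zariski tangent space $V=T_0S$ the $(0,2)$-form
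\begin{equation}\label{eq:eta}
v\lrcorner\,\omega=\omega(v\,\cdot,\cdot)+\omega(\cdot,v\,\cdot)
\end{equation}
is $\db$-exact \cite{fu,sch}. Orthogonal projection embeds the germ $S$ into $V$. Its inverse extends holomorphically to a ball $B\subset V$, and the extension becomes equivariant after averaging. Thus $S$ will be regarded as a subset of $B$, as in Section~\ref{se:git}.

In this way almost complex structures $I_b$ are defined for all $b\in B$, with $I_{kb}=k_*I_b$. They are integrable for $b\in S$ and give a family $\cX\to S$ with underlying space $M\times S$. The derivative at $b=0$ in the direction $v$ will be indicated by a dot. Then $\dot I(iv)=I\dot I(v)$, and $\dot I(v)$ is orthogonal in $L^2$ to all Lie derivatives $L_ZI$, because $v$ is harmonic. By Lemma~\ref{le:gamma} below $\kappa$ is a \ka\ class on each $X_s$. So $\cX\to S$ is a family of polarized manifolds, and as such it is complete at each of its points.

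The algebra $\fk\otimes\C$ acts on $\cX$ by holomorphic vector fields. For $\xi\in\fk$ the elements $\xi$ and $i\xi$ correspond to the real fields
\begin{equation}\label{eq:lift}
(\xi,\ \xi s)\qquad\text{and}\qquad(I_s\xi,\ i\xi s)
\end{equation}
on $M\times S$. Since $M$ is compact, their flows exist as long as those on $S$ do. By Lemma~\ref{le:convex}, {\em points of $S$ in the same $G$-orbit have isomorphic fibers}.

\subsection{The moment map}
Let $\cJ$ be the space of almost complex structures compatible with $\omega$, and let $\Scal$ denote the hermitian scalar curvature. According to Fujiki \cite{fu2} and Donaldson \cite{do}, there is a constant $c_0>0$ such that the closed $2$-form $\Omega_\cJ(A,A')=c_0\langle JA,A'\rangle_{L^2}$ satisfies
\begin{equation}\label{eq:DF}
\int_M u\; d\Scal_J(A)\,\omega^m=\Omega_\cJ(-L_{\xi_u}J,A)
\end{equation}
for all $J\in\cJ$, $A\in T_J\cJ$ and $u\in C^\infty(M,\R)$. The sign will matter, and it can be checked at $J=I$. The variation $A=L_{\nabla u}I=-IL_{\xi_u}I$ is equivalent to the variation $-dd^cu$ of $\omega$, and for it both sides are non-negative.

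\subsection{Geodesics}
Let $(Y,\alpha)$ be a compact \ka\ manifold. For a \ka\ potential $u$ write $\alpha_u=\alpha+dd^cu$, and let $R_u$ be the scalar curvature of $\alpha_u$ minus its average. By Chen \cite{ch} two smooth potentials $u,u'$ are joined by a weak geodesic. Its velocities $p$ at $u$ and $p'$ at $u'$ are related to the Mabuchi distance by
$$
d(u,u')^2=\int_Y p^2\alpha_u^m=\int_Y p'^2\alpha_{u'}^m .
$$
Along smooth paths of potentials one has (\cite[Thm.~6]{ch}, see also \cite{c-c})
\begin{equation}\label{eq:firstvar}
\frac12\frac d{dt}\,d(u_t,u'_t)^2=\int_Y p'\,\partial_tu'_t\;\alpha_{u'_t}^m-\int_Y p\;\partial_tu_t\;\alpha_{u_t}^m .
\end{equation}
The convexity of the K-energy, together with the bound for its slopes at the end points \cite[Thm.~1.1, Lemma~3.5]{b-b}, gives
\begin{equation}\label{eq:monotone}
\int_Y p'R_{u'}\,\alpha_{u'}^m\le\int_Y p\,R_u\,\alpha_u^m .
\end{equation}
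Finally, by \cite[Thm.~3]{da} there is a constant $C$, independent of $u$ and $u'$, with
\begin{equation}\label{eq:darvas}
\int_Y|u-u'|^2(\alpha_u^m+\alpha_{u'}^m)\le C\,d(u,u')^2 .
\end{equation}

\section{Local Theory}\label{se:local}
The ball $B$ will be replaced by a smaller one finitely many times. Estimates of the form $O(\cdot)$ for tensors on $M$ hold in every $C^k$ norm.

\subsection{Isomorphisms of neighboring fibers}

\begin{lemma}\label{le:isom}
For sufficiently small $B$ the following hold.
\begin{itemize}
\item[(i)] If $s_j,s_j'\to0$, and biholomorphic maps $X_{s_j}\to X_{s'_j}$ converge uniformly to the identity of $M$, then $s'_j\in Gs_j$ for large $j$.
\item[(ii)] If the pull-back of $\cX$ to a holomorphic curve in $S$ is locally trivial, then $\pi$ is locally constant on the curve.
\item[(iii)] $\dim\Aut(X_s)=\dim\Aut(X)-\dim Gs$ for $s\in S$.
\end{itemize}
\end{lemma}
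\begin{proof}
The biholomorphic maps $X_s\to X_{s'}$ are represented by a complex space $\cI\to S\times S$, possibly non-reduced. It is open in a relative Douady space \cite{po} and carries the topology of uniform convergence. Regard $\cI$ as a space over the first factor $S$.

A tangent vector at $\mathrm{id}_X$ to the fiber over $0$ consists of some $v\in V$ and a trivialization of the corresponding first order deformation. Since $V\subset H^1(X,T_X)$, it follows that $v=0$. Hence this tangent space is $H^0(X,T_X)$, of dimension $r$ say, and the germ of $\cI$ at $\mathrm{id}_X$ embeds over $S$ into $S\times\C^r$.

Choose a subspace $\fa\subset\fk\otimes\C$ that maps isomorphically onto $H^0(X,T_X)$. The flows at time one define a holomorphic germ
$$
S\times\fa\to\cI,\qquad (s,\xi)\mapsto\big(X_s\to X_{\exp(\xi)s}\big).
$$
Its composition with the embedding has an invertible derivative along the fiber, and so it is locally biholomorphic. Therefore $S\times\fa\to\cI$ is itself biholomorphic near $(0,0)$. After shrinking $B$, this holds near every point $(s,0)$, whose image is $\mathrm{id}_{X_s}$.

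This proves (i). It also proves (ii), because a local trivialization gives a curve in $\cI$ through $\mathrm{id}_{X_s}$. For (iii), the germ of $\Aut(X_s)$ at the identity is identified with the fiber over $s$ of the map $\fa\to Gs$, $\xi\mapsto\exp(\xi)s$. This map is a submersion at $0$, since the action of $\fk\otimes\C$ on $V$ factors through $H^0(X,T_X)$.
\end{proof}

The data belonging to a second cscK manifold $X'$ will be marked with a prime.

\begin{lemma}\label{le:limit}
Let $s_j\to0$ and $s'_j\to0$. Let $f_j:X_{s_j}\to X'_{s'_j}$ be isomorphisms of polarized manifolds that are uniformly bi-Lipschitz with respect to $g$ and $g'$. Then a subsequence converges uniformly to an isomorphism $X\to X'$.
\end{lemma}
\begin{proof}
A subsequence converges to a homeomorphism $f$. In local product coordinates of the two families $f$ is a uniform limit of holomorphic maps, so it is biholomorphic. It is homotopic to $f_j$ for large $j$, whence $f^*\kappa'=\kappa$.
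\end{proof}

\subsection{Reduction to finite dimensions}
Since $S$ may be singular, all objects will be constructed over $B$.

\begin{lemma}\label{le:gamma}
There is a smooth $K$-equivariant family of real $1$-forms $\gamma_b$ with $\gamma_0=0$ and the following properties.
\begin{itemize}
\item[(i)] For $s\in S$ the form $\omega+d\gamma_s$ is \ka\ on $X_s$.
\item[(ii)] The $(0,2)$-part of $\omega+d\gamma_b$ with respect to $I_b$ is $O(|b|^2)$.
\item[(iii)] The $(0,1)$-part of $\dot\gamma(v)$ is complex linear in $v$.
\end{itemize}
\end{lemma}
\begin{proof}
On $(0,q)$-forms for $I_b$ let $\db_b$ be the $(0,q+1)$-component of $d$. Let $\Box_b$ be its Laplacian on $(0,2)$-forms for the metric $\frac12(g+I_b^*g)$. Identify these forms by projection with the $(0,2)$-forms for $I$, and let $H$ be the harmonic projector of $\Box_0$. Then $\Box_b+H$ is invertible for small $b$. Denote by $\eta_b$ the $(0,2)$-part of $\omega$, and set
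$$
\zeta_b=(\Box_b+H)^{-1}\eta_b,\qquad \gamma_b=-2\,\mathrm{Re}\,\db_b^*\zeta_b .
$$
For $s\in S$ the form $\eta_s$ is $\db_s$-exact, so it lies in the image of $\Box_s$. The images of $\Box_s$ and $H$ span all $(0,2)$-forms. Their sum is direct, because $h^{0,2}(X_s)$ equals the rank of $H$. Hence $\Box_s\zeta_s=\eta_s$. The form $\eta_s-\db_s\db_s^*\zeta_s$ is then both $\db_s$-exact and $\db^*_s$-exact, so that it vanishes. This is (i).

Up to a constant factor $\dot\eta(v)$ is the form \eqref{eq:eta}, which is complex linear in $v$ and $\db$-exact. The $(0,1)$-part of $\dot\gamma(v)$ equals $-\db^*(\Box_0+H)^{-1}\dot\eta(v)$. This gives (ii) and (iii).
\end{proof}

For a small function $f$ set $\omega_{b,f}=\omega+d(\gamma_b+d_b^cf)$, where $d_b^cf=-df\circ I_b$. Let $J_{b,f}$ be the compatible almost complex structure obtained by polar decomposition of $\omega_{b,f}$ with respect to the symmetric part of $\omega_{b,f}(\cdot,I_b\cdot)$. It depends smoothly on the values of $I_b$ and $\omega_{b,f}$, and it equals $I_b$ wherever $\omega_{b,f}$ has type $(1,1)$ for $I_b$.

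The fourth order operator $\Scal(\omega_{b,f},J_{b,f})$ has the derivative $-L$ with respect to $f$ at $(0,0)$. By the implicit function theorem in H\"older spaces there is a unique small $f_b\perp\R\oplus\fh$ for which this function lies in $\R\oplus\fh$. By uniqueness $f_b$ is equivariant with $f_0=0$, and by elliptic regularity it is smooth on $M\times B$. With $\theta_b=\gamma_b+d^c_bf_b$, $\omega_b=\omega+d\theta_b$ and $J_b=J_{b,f_b}$ one has
\begin{equation}\label{eq:scal}
\Scal(\omega_b,J_b)=\mathrm{const}+h_b,\qquad h_b\in\fh,\quad h_0=0 .
\end{equation}
By Lemma~\ref{le:gamma}, $J_b=I_b+O(|b|^2)$. For $s\in S$ the form $\omega_s$ is \ka\ on $X_s$, and $J_s=I_s$.

Let $\psi_b$ be the flow at time one of the fields $Z_t$ with $\iota_{Z_t}(\omega+t\,d\theta_b)=-\theta_b$. Then $\psi_b^*\omega_b=\omega$, and $\Phi(b)=\psi_b^*J_b$ defines a smooth $K$-equivariant map $\Phi:B\to\cJ$. Set $\Omega=\Phi^*\Omega_\cJ$, and let $\nu(b)$ be the orthogonal projection of $\Scal(\omega,\Phi(b))$ to $\fh$. By \eqref{eq:DF}
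\begin{equation}\label{eq:mom}
d\langle\nu,h\rangle=\Omega(\xi_hb,\,\cdot\,)\qquad\text{for }h\in\fh .
\end{equation}
Since $\nu(b)$ is the projection of $h_b\circ\psi_b$,
\begin{equation}\label{eq:nuh}
\nu(b)=h_b+O(|b|\,|h_b|).
\end{equation}
In particular, {\em if $s\in S$ and $\nu(s)=0$, then $\omega_s$ is a cscK metric on $X_s$}.

\begin{proposition}\label{pr:positive}
The value $\Omega_0$ of $\Omega$ at the origin is the \ka\ form of a $K$-invariant hermitian inner product on $V$.
\end{proposition}
\begin{proof}
Define $Z(v)$ by $\iota_{Z(v)}\omega=-\dot\gamma(v)$. Then
$$
\dot\Phi(v)=A(v)-L_{\nabla\dot f(v)}I,\qquad\text{where}\quad A(v)=\dot I(v)+L_{Z(v)}I .
$$
Lemma~\ref{le:gamma}(iii) gives $Z(iv)=IZ(v)$. As $I$ is integrable, $L_{IZ}I=IL_ZI$, and hence $A(iv)=IA(v)$.

In the $L^2$ completion of $T_I\cJ$ let $P$ be the closure of the space of all $L_{\xi_u}I$. Because the scalar curvature of $I$ is constant, \eqref{eq:DF} shows that $P$ is isotropic, that is, $P\perp IP$. Let $\Pi$ be the orthogonal projection onto the complement of $P\oplus IP$. It commutes with $I$. Since $L_{\nabla u}I\in IP$, one has $\Pi\dot\Phi(v)=\Pi A(v)$.

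By \eqref{eq:scal} the function $d\Scal_I(\dot\Phi(v))$ lies in $\R\oplus\fh$. By \eqref{eq:DF} it is orthogonal to this space, and so it vanishes. Again by \eqref{eq:DF} it follows that $\dot\Phi(v)\perp IP$. Thus $\dot\Phi(v)-\Pi A(v)\in P$, and
$$
\Omega_0(v,w)=c_0\langle I\,\Pi A(v),\Pi A(w)\rangle_{L^2}.
$$
If $\Pi A(v)=0$, then $\dot I(v)$ is a limit of Lie derivatives of $I$. It is also orthogonal to them, and therefore $v=0$.
\end{proof}

Integration of \eqref{eq:mom} along rays gives
\begin{equation}\label{eq:ray}
\langle\nu(b),h\rangle=\int_0^1t\,\Omega_{tb}(\xi_hb,b)\,dt=\tfrac12\Omega_0(\xi_hb,b)+O(|b|^3|h|).
\end{equation}
In particular $\nu(b)$ and $h_b$ are $O(|b|^2)$.

\subsection{The flow of the moment map}
Consider the differential equation
\begin{equation}\label{eq:flow}
\partial_ts=-i\,\xi_{\nu(s)}\,s .
\end{equation}
A solution that starts in $S$ stays in $S$, and in one $G$-orbit, as long as it stays in $B$.

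\begin{proposition}\label{pr:flow}
For $s\in S$ close to $0$ the solution $s(t)$ with $s(0)=s$ exists for all $t\ge0$. It converges to a point $s_\infty\in S$ with $\nu(s_\infty)=0$, and $s_\infty\to0$ as $s\to0$. Moreover:
\begin{itemize}
\item[(i)] If $s$ is polystable, then $s_\infty\in Gs$, and $X_s$ is a cscK manifold.
\item[(ii)] If $s$ is null, then $s_\infty=0$ and $\int_0^\infty|s(t)|^3dt<\infty$.
\end{itemize}
\end{proposition}
\begin{proof}
Set $E=|\nu|^2$. By \eqref{eq:mom} one has $dE=2\,\Omega(\xi_{\nu(b)}b,\cdot)$. Together with Proposition~\ref{pr:positive} this gives, along a solution near $0$,
$$
|dE|\le C|\partial_ts|,\qquad \partial_tE\le-c\,|\partial_ts|^2 .
$$
By the equivariant Darboux theorem there are smooth coordinates in which $\Omega$ is constant and $K$ acts linearly. In these coordinates $\nu$ is quadratic. So the \L ojasiewicz inequality $|dE|\ge cE^\tau$ holds near $0$ for some $0<\tau<1$. Unless the solution is stationary, it follows that $-\partial_t(E^{1-\tau})\ge c|\partial_ts|$. Hence its length is at most $CE(s)^{1-\tau}$. This proves existence, convergence, and $s_\infty\to0$. At the limit the right side of \eqref{eq:flow} vanishes, so that $dE=0$ and therefore $E=0$.

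Assertion (i) follows, since $s_\infty$ lies in the closure of $Gs$.

By Section~\ref{su:aut} the fields $\xi_h$ account for the whole action of $\fk$ on $V$. If $\Omega_0(\xi_hb,b)=0$ for all $h$, then $b$ is therefore polystable, by Proposition~\ref{pr:positive} and fact (a). The null points form a closed cone, whose only polystable point is $0$. Thus \eqref{eq:ray} gives $|\nu(b)|\ge c|b|^2$ for small null points $b$. This shows $s_\infty=0$. Taking $h=\nu(b)$ in \eqref{eq:ray} yields $|\nu(b)|^2\le C|\xi_{\nu(b)}b|\,|b|$. Hence $|\partial_ts|\ge c|s|^3$, and (ii) follows from the finiteness of the length.
\end{proof}

\subsection{Fibers over null points}

\begin{lemma}\label{le:calabi}
Let $s\in S$ be a null point close to $0$, and let $\alpha\in\kappa$ be a \ka\ form on $X_s$. There are isomorphisms $F_t:X_s\to X_{s(t)}$ and a smooth path of potentials $u_t$ with $\alpha_{u_t}=F_t^*\omega_{s(t)}$ and
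$$
\partial_tu_t=R_{u_t}+e_t,\qquad\int_0^\infty\|e_t\|_{L^2(\alpha_{u_t}^m)}\,dt<\infty .
$$
\end{lemma}
\begin{proof}
Lift the flow \eqref{eq:flow} by means of \eqref{eq:lift}. The resulting maps $F_t$ form the flow of the fields $W_t=-I_{s(t)}\xi_{\nu(s(t))}$ on $M$. Write $b=s(t)$. By \eqref{eq:nuh} and \eqref{eq:ray},
$$
W_t=\nabla h_b+O(|b|^3),\qquad \partial_ts=O(|b|^3).
$$
Since $h_b=O(|b|^2)$, it follows that
$$
(F_t)_*\,\partial_t\big(F_t^*\omega_{s(t)}\big)=L_{W_t}\omega_b+\partial_t\omega_{s(t)}=dd^c_bh_b+O(|b|^3).
$$
By \eqref{eq:scal} the first term on the right is $dd_b^c\Scal(\omega_b)$. The remainder is an exact real $(1,1)$-form on $X_b$. It is therefore $dd^c_b$ of a function of mean zero, whose Laplacian is $O(|b|^3)$. The metrics $\omega_b$ are uniformly close to $\omega$, so that this function has $L^2$ norm $O(|b|^3)$. Let $e_t$ be its pull-back by $F_t$, and define $u_t$ by integration in $t$. Now Proposition~\ref{pr:flow}(ii) applies.
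\end{proof}

\begin{proposition}\label{pr:null}
Let $X$ and $X'$ be cscK manifolds, and let $s\in S$ and $s'\in S'$ be null points for which Proposition~\ref{pr:flow} holds. If $X_s\simeq X'_{s'}$, then $X\simeq X'$.
\end{proposition}
\begin{proof}
Identify both fibers with one polarized manifold $Y$, and let $u_t$, $u'_t$ be the paths from Lemma~\ref{le:calabi}. By \eqref{eq:firstvar}, \eqref{eq:monotone} and the Cauchy-Schwarz inequality,
$$
\frac12\frac d{dt}\,d(u_t,u'_t)^2\le d(u_t,u'_t)\,\big(\|e_t\|+\|e'_t\|\big).
$$
Hence $d(u_t,u'_t)$ is bounded.

Write $\beta=\alpha_{u_t}$, $\beta'=\alpha_{u'_t}$ and $w=u'_t-u_t$. The two metrics are isometric to $\omega_{s(t)}$ and $\omega'_{s'(t)}$, which converge smoothly. So their curvatures are bounded, and their Green functions are bounded below, uniformly in $t$. With $\Delta_\beta=\tr_\beta dd^c$ one has $\Delta_\beta w>-m$ and $\Delta_{\beta'}w<m$. By \eqref{eq:darvas} the averages of $w$ with respect to both metrics are bounded. Green's formula for $\beta$ now bounds $w$ from above, and that for $\beta'$ bounds it from below.

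The Chern-Lu inequality for the identity map reads
$$
\Delta_{\beta'}\log\tr_{\beta'}\beta\ge-C-C\tr_{\beta'}\beta ,
$$
with $C$ independent of $t$. Furthermore $\Delta_{\beta'}w=m-\tr_{\beta'}\beta$. Thus $\tr_{\beta'}\beta\le C+(C+1)m$ at a maximum point of $\log\tr_{\beta'}\beta-(C+1)w$. Since $w$ is bounded, $\tr_{\beta'}\beta$ is bounded everywhere. The same holds with $\beta$ and $\beta'$ interchanged.

Consequently the isomorphisms $F'_t\circ F_t^{-1}:X_{s(t)}\to X'_{s'(t)}$ are uniformly bi-Lipschitz. Both parameters tend to $0$, and Lemma~\ref{le:limit} gives the claim.
\end{proof}

\subsection{The size of the parameter spaces}\label{su:choice}

\begin{lemma}\label{le:inj}
Let $s_j\to0$ in $S$ and $s'_j\to0$ in $S'$ be polystable points with $X_{s_j}\simeq X'_{s'_j}$. Then $X\simeq X'$. If the two families are the same, then $\pi(s_j)=\pi(s'_j)$ for infinitely many $j$.
\end{lemma}
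\begin{proof}
By Proposition~\ref{pr:flow} the points can be moved within their orbits to zeros of $\nu$ and $\nu'$, which still tend to $0$. Then $\omega_{s_j}$ and $\omega'_{s'_j}$ are cscK metrics. By the uniqueness of such metrics the isomorphisms $f_j$ can be chosen to be isometries. By Lemma~\ref{le:limit} a subsequence converges to an isomorphism $k:X\to X'$, which is again an isometry.

If the families are the same, then $k\in K$, and Lemma~\ref{le:isom}(i) applies to the maps $k^{-1}\circ f_j:X_{s_j}\to X_{k^{-1}s'_j}$.
\end{proof}

For each cscK manifold $X$ the ball $B$ is now fixed so small that:
\begin{itemize}
\item Lemma~\ref{le:isom} holds, and $\cX\to S$ is complete at every point.
\item Proposition~\ref{pr:flow} holds for all $s\in S$, the flow being taken in a larger ball.
\item Polystable points of $S$ with isomorphic fibers have the same image under $\pi$.
\end{itemize}
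The last condition can be met by Lemma~\ref{le:inj}. Let $\cM$ be the set of isomorphism classes of cscK manifolds. Taking the fiber at a polystable point over $q\in S\git G$ defines an {\em injective} map
$$
c_X:S\git G\to\cM .
$$

\section{Existence of the moduli space}
The results can now be stated. In both theorems the \ka\ classes and the automorphism groups are arbitrary.

\begin{theorem}\label{th:unique}
Up to isomorphism, a polarized manifold degenerates to at most one cscK manifold.
\end{theorem}

\begin{theorem}\label{th:main}
The moduli space $\cM$ of cscK manifolds exists. The maps $c_X$ are open embeddings of the analytic GIT-quotients $S\git G$, and a fiber $X_s$ is a cscK manifold if and only if $s$ is polystable. The weak normalization $\widehat\cM$ is a coarse moduli space with distinguished topology.
\end{theorem}

\subsection{Outline of the proof}
The point to be shown is that $c_X(\pi(s))$ depends only on the manifold $X_s$. This is reduced to Proposition~\ref{pr:null} by passing to the Kuranishi family of the fiber at a closed orbit. The base change maps between Kuranishi families then descend to the quotients and serve as transition maps. Only property (iv) requires weak normality.

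\subsection{Uniqueness of degenerations}

\begin{proposition}\label{pr:indep}
Each fiber $X_s$ degenerates to the cscK manifold $c_X(\pi(s))$. If $X_s\simeq X'_{s'}$, then $c_X(\pi(s))=c_{X'}(\pi'(s'))$.
\end{proposition}
\begin{proof}
Let $s_0\in S$ be a minimal point over $\pi(s)$, and set $Z=X_{s_0}$. By (b) there is a holomorphic curve $\sigma(z)=\lambda(z)gs$ with $\sigma(0)=s_0$. For small $z\ne0$ the point $\sigma(z)$ lies in $S$, and its fiber is isomorphic to $X_s$. This proves the first claim.

Over the punctured disc the pull-back of $\cX$ is locally trivial, since the generator of $\lambda$ lifts to a holomorphic vector field on $\cX$. By completeness, the germ of $\cX$ at $s_0$ is induced by a map $\varphi:(S,s_0)\to(S_Z,0)$ to the parameter space chosen for $Z$. By Lemma~\ref{le:isom}(ii) the map $\pi_Z\circ\varphi\circ\sigma$ is constant on a small punctured disc. By continuity its value is $\pi_Z(0)$. So $X_s$ is isomorphic to the fiber at a null point of $S_Z$.

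The same argument applies to $X'_{s'}$ and the corresponding manifold $Z'$. Now $Z\simeq Z'$ by Proposition~\ref{pr:null}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unique}]
Let $Y$ degenerate to the cscK manifold $X$. By completeness $Y\simeq X_{s_j}$ for a sequence $s_j\to0$ in $S$. By Proposition~\ref{pr:indep} and the injectivity of $c_X$, the point $\pi(s_j)$ does not depend on $j$. So it equals $\pi(0)$, and the $s_j$ are null. The same holds for any other cscK degeneration of $Y$, and Proposition~\ref{pr:null} applies.
\end{proof}

\subsection{Gluing the analytic GIT-quotients}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $c_X(q)=c_{X'}(q')$. Choose minimal points $s_0\in S$ and $s'_0\in S'$ over $q$ and $q'$. Their fibers are isomorphic, so that the germ of $\cX$ at $s_0$ is induced by a holomorphic map $\varphi:(S,s_0)\to(S',s'_0)$. By Proposition~\ref{pr:indep}
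$$
c_{X'}\circ\pi'\circ\varphi=c_X\circ\pi
$$
near $s_0$. As $c_{X'}$ is injective, $\pi'\circ\varphi$ is constant on the fibers of $\pi$. By Lemma~\ref{le:descent}(i) the map $c_{X'}^{-1}\circ c_X$ is defined and holomorphic near $q$. Hence the maps $c_X$ are the charts of a reduced complex structure on $\cM$.

If the classes of $X$ and $X'$ have no disjoint neighborhoods, then there are minimal points $s_j\to0$ and $s'_j\to0$ with isomorphic fibers. Lemma~\ref{le:inj} gives $X\simeq X'$. Thus $\cM$ is Hausdorff.

Property (i) of Definition~\ref{de:moduli} holds by construction. The map in (ii) is well defined by Theorem~\ref{th:unique}. Every semistable manifold occurs as a fiber $X_s$, and the families $\cX\to S$ are complete at all points. So a family of semistable manifolds is locally induced by a holomorphic map $\varphi$ to some $S$. By Proposition~\ref{pr:indep} the map in (ii) is then $c_X\circ\pi\circ\varphi$, which is holomorphic. If $\chi$ is as in (iii), then $\chi\circ c_X\circ\pi$ is holomorphic on $S$, and $\chi\circ c_X$ is holomorphic by Lemma~\ref{le:descent}(i).

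Fibers at polystable points are cscK manifolds by Proposition~\ref{pr:flow}. Conversely, let $X_s$ be a cscK manifold, and let $s_0\in S$ be a polystable point over $\pi(s)$. Then $X_s$ degenerates both to itself and to $X_{s_0}$, so that the two are isomorphic. By Lemma~\ref{le:isom}(iii) the orbits $Gs$ and $Gs_0$ have the same dimension. By (a) they coincide.

The argument for (iv) is the one used for vector bundles in \cite{b-s}. By Lemma~\ref{le:descent}(ii), outside a nowhere dense analytic set the identity of $\cM$ is locally induced by a family of cscK manifolds. Hence a map $\chi$ as in (iv) is holomorphic at the regular points outside this set. Being continuous, it is holomorphic at all regular points by Riemann's extension theorem. It is therefore holomorphic on the weakly normal space $\widehat\cM$.
\end{proof}

The polystable points form a constructible subset of $V$. Together with the completeness of the families $\cX\to S$ this has the following consequence.

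\begin{corollary}
In any family of polarized manifolds the semistable fibers form an open subset of the base. Within this subset the locus of cscK fibers is locally analytically constructible.
\end{corollary}

\begin{thebibliography}{Schw}

\bibitem[BB]{b-b} R.~Berman, B.~Berndtsson: Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics. J. Amer. Math. Soc. {\bf 30} (2017), 1165--1196.

\bibitem[Bi]{bi} D.~Birkes: Orbits of linear algebraic groups. Ann. of Math. {\bf 93} (1971), 459--475.

\bibitem[Br]{br} T.~Br\"onnle: Deformation constructions of extremal metrics. Thesis, Imperial College London, 2011.

\bibitem[BS]{b-s} N.~Buchdahl, G.~Schumacher: An analytic application of Geometric Invariant Theory II: Coarse moduli spaces. arXiv preprint, 2021.

\bibitem[CC]{c-c} E.~Calabi, X.~Chen: The space of K\"ahler metrics II. J. Differential Geom. {\bf 61} (2002), 173--193.

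\bibitem[Ch]{ch} X.~Chen: The space of K\"ahler metrics. J. Differential Geom. {\bf 56} (2000), 189--234.

\bibitem[CS]{c-s} X.~Chen, S.~Sun: Calabi flow, geodesic rays, and uniqueness of constant scalar curvature K\"ahler metrics. Ann. of Math. {\bf 180} (2014), 407--454.

\bibitem[Da]{da} T.~Darvas: The Mabuchi geometry of finite energy classes. Adv. Math. {\bf 285} (2015), 182--219.

\bibitem[DH]{d-h} R.~Dervan, M.~Hallam: The universal structure of moment maps in complex geometry. arXiv:2304.01149.

\bibitem[DN]{d-n} R.~Dervan, P.~Naumann: Moduli of polarised manifolds via canonical K\"ahler metrics. arXiv:1810.02576.

\bibitem[Doa]{doa} A.-K.~Doan: Equivariant Kuranishi family of complex compact manifolds. Manuscripta Math. {\bf 167} (2022).

\bibitem[Don]{do} S.~K.~Donaldson: Remarks on gauge theory, complex geometry and 4-manifold topology. In: Fields Medallists' Lectures, World Scientific, 1997, 384--403.

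\bibitem[Fu1]{fu} A.~Fujiki: Coarse moduli space for polarized compact K\"ahler manifolds. Publ. RIMS {\bf 20} (1984), 977--1005.

\bibitem[Fu2]{fu2} A.~Fujiki: Moduli space of polarized algebraic manifolds and K\"ahler metrics. Sugaku Expositions {\bf 5} (1992), 173--191.

\bibitem[FS]{f-s} A.~Fujiki, G.~Schumacher: The moduli space of extremal compact K\"ahler manifolds and generalized Weil-Petersson metrics. Publ. RIMS {\bf 26} (1990), 101--183.

\bibitem[He]{he} P.~Heinzner: Geometric invariant theory on Stein spaces. Math. Ann. {\bf 289} (1991), 631--662.

\bibitem[In]{in} E.~Inoue: The moduli space of Fano manifolds with K\"ahler-Ricci solitons. Adv. Math. {\bf 357} (2019), 106841.

\bibitem[KN]{k-n} G.~Kempf, L.~Ness: The length of vectors in representation spaces. Lecture Notes in Math. {\bf 732}, Springer, 1979, 233--243.

\bibitem[Ku]{ku} M.~Kuranishi: New proof for the existence of locally complete families of complex structures. Proc. Conf. Complex Analysis (Minneapolis 1964), Springer, 1965, 142--154.

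\bibitem[LS]{l-s} C.~LeBrun, S.~R.~Simanca: Extremal K\"ahler metrics and complex deformation theory. Geom. Funct. Anal. {\bf 4} (1994), 298--336.

\bibitem[Lu]{lu} D.~Luna: Slices \'etales. M\'em. Soc. Math. France {\bf 33} (1973), 81--105.

\bibitem[Or]{or} A.~Ortu: Moment maps and stability of holomorphic submersions. arXiv preprint, 2024.

\bibitem[Po]{po} G.~Pourcin: Th\'eor\`eme de Douady au-dessus de $S$. Ann. Scuola Norm. Sup. Pisa {\bf 23} (1969), 451--459.

\bibitem[Schu]{sch} G.~Schumacher: Moduli of polarized K\"ahler manifolds. Math. Ann. {\bf 269} (1984), 137--144.

\bibitem[Schw]{schw} G.~W.~Schwarz: The topology of algebraic quotients. Progr. Math. {\bf 80}, Birkh\"auser, 1989, 135--151.

\bibitem[SD]{sd} Z.~Sj\"ostr\"om Dyrefelt: On K-polystability of cscK manifolds with transcendental cohomology class (with an appendix by R.~Dervan). Int. Math. Res. Not. (2020).

\bibitem[Sn]{sn} D.~M.~Snow: Reductive group actions on Stein spaces. Math. Ann. {\bf 259} (1982), 79--97.

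\bibitem[Sz]{sz} G.~Sz\'ekelyhidi: The K\"ahler-Ricci flow and K-polystability. Amer. J. Math. {\bf 132} (2010), 1077--1090.

\end{thebibliography}

\end{document}
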